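\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\C}{\mathcal C}\newcommand{\G}{\mathcal G}\newcommand{\D}{\mathcal D}\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lk}{lk}\DeclareMathOperator{\Bl}{Bl}\DeclareMathOperator{\tr}{tr}
\theoremstyle{definition}
\newtheorem{main}{Theorem}\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{On knots of finite concordance order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Livingston and Naik that every knot of algebraic order $4$ has infinite order in the topological concordance group $\C$. The proof turns Casson--Gordon invariants and twisted Alexander polynomials into homomorphisms from $\C$ to sums of copies of $\Z$ and $\Z_2$. This extends the infinite order criteria of Collins to branched covers with arbitrary homology.

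We also show that the Alexander polynomial of a knot of finite order satisfies a weak form of the Hartley--Kawauchi condition for amphicheiral knots.

Two applications follow. The knot $12n_{846}$, left open by Collins, has infinite order. The twist knots other than the unknot, $4_1$ and $6_1$ are linearly independent in $\C$.
\end{abstract}

\section{Introduction}

This section describes the problem, the earlier work on it, and our results. We work in the topological locally flat category, so all conclusions about infinite order and independence also hold smoothly.

\subsection{Which knots can have finite order?}

Levine \cite{Lev} mapped the concordance group $\C$ onto the algebraic concordance group $\G\cong\Z^\infty\oplus\Z_2^\infty\oplus\Z_4^\infty$. All the known torsion in $\C$ comes from negative amphicheiral knots (see \cite{DLS}), and has order $2$. Livingston and Naik conjectured that a knot of order $4$ in $\G$ always has infinite order in $\C$ \cite[Conjecture 1.4]{LN01}. Write $\Sigma_k$ for the $k$-fold branched cover. They proved the conjecture when some primary part of $H_1(\Sigma_2)$ is $\Z_{p^n}$, with $p\equiv3$ mod $4$ and $n$ odd. Later they excluded order $4$ when the $3$-primary part is $\Z_3\oplus\Z_{3^{2i}}$ \cite{LN09}.

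The difficulty is that one must control every metaboliser of every multiple of the knot. Building on \cite{KL01,Tam,HKL}, Collins \cite{Col} did this with twisted Alexander polynomials when the relevant homology is cyclic or a sum of two eigenlines; see also \cite{CKL}. Of the $325$ prime knots with at most $12$ crossings whose order was then unknown, she settled all but $12a_{631}$ and $12n_{846}$. Seeliger has since found that $12a_{631}$ is ribbon (see \cite{Lam}). Criteria for arbitrary homology and the Livingston--Naik conjecture are both posed as problems in \cite[Chapter 10]{Col}.

\subsection{Main results}

\begin{main}\label{A}
Every knot of algebraic order $4$ has infinite order in $\C$. In particular, Levine's homomorphism $\C\to\G$ does not split.
\end{main}

Let $k$ be a prime power and $p$ a prime. Say that $K$ \emph{passes the $(k,p)$-test} if the $p$-primary part of $H_1(\Sigma_k)$ has an invariant metaboliser on which the Casson--Gordon invariant is constant and, for odd $p$, the twisted Alexander polynomial is constant up to norms. Slice knots pass every such test. For an algebraically slice knot the constant values are necessarily trivial.

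\begin{main}\label{B}
The knots which pass the $(k,p)$-test form the kernel of a homomorphism $\Phi_{k,p}$ from $\C$ to a direct sum of copies of $\Z$ and $\Z_2$. There is a surjection $\C\to\Z^\infty\oplus\Z_2^\infty$ through which Levine's homomorphism and all the $\Phi_{k,p}$ factor.
\end{main}

Thus $K$ has infinite order as soon as $2K$ fails a single test, whatever the homology of the cover. Nothing stronger can be extracted from that test, because if $2K$ passes it then so does every even multiple of $K$.

Our third theorem involves only the Alexander polynomial. Throughout, $\delta$ is a non-constant symmetric irreducible integer polynomial with $\delta(1)=\pm1$, and $E=\Q[t^{\pm1}]/(\delta)$, with involution $\bar t=t^{-1}$. Call $\delta$ \emph{exceptional} if there is an $\alpha\in E$ such that
\[ \alpha\bar\alpha=-1\qquad\text{and}\qquad \alpha^m=t^j\ \text{ for some integers } m\geq1 \text{ and } j. \]

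\begin{main}\label{C}
If $\delta$ is not exceptional, there is a homomorphism $\nu_\delta\colon\C\to\Z$ such that $\nu_\delta(K)$ is congruent modulo $2$ to the exponent of $\delta$ in $\Delta_K$. Hence $K$ has infinite order whenever this exponent is odd. The hypothesis holds if none of $-1$, $t$, $-t$ is a square in $E$.
\end{main}

The last condition says that $\delta(t^2)$ and $\delta(-t^2)$ are irreducible over $\Q$ and that $\delta$ is irreducible over $\Q(i)$. For a negative amphicheiral knot, the work of Hartley and Kawauchi \cite{HK,Har} shows that every symmetric factor of odd exponent is exceptional, with $\alpha^2=t$. Theorem \ref{C} recovers a weak form of this for all knots of finite order.

\begin{main}\label{D}
\begin{enumerate}
\item[(a)] The knot $12n_{846}$ has infinite order in $\C$.
\item[(b)] The twist knots $K_n$, $n\neq0,1,2$, are linearly independent in $\C$.
\end{enumerate}
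\end{main}

Here $K_0$, $K_1$, $K_2$ are the unknot, $4_1$ and $6_1$. The smooth analogue of (b) is due to Lisca \cite{Lis}, and Kim \cite{Kim} showed that no non-trivial combination is ribbon. Topological independence was known for subfamilies; see \cite{Tam,Kim,Dav}.

\subsection{Outline and sources of the method}

Section \ref{S2} collects background. Section \ref{S3} computes the Witt group of linking forms equipped with a function. Witt groups of this kind were introduced by Gilmer \cite{Gil83,Gil93}, and our set-up avoids the cancellation problem noted by Friedl \cite[Section 8.3]{Fri}. The key fact is that, after a reduction, every metaboliser simply matches summands in pairs. A special case appears in \cite{KL01} and is the basis of the criteria in \cite{Col}. We obtain it by the finite difference argument familiar from the Darmois--Skitovich theorem.

Section \ref{S4} proves Theorems \ref{A} and \ref{B}, using only classical Casson--Gordon theory. Section \ref{S5} proves Theorem \ref{C}. It extends the metabelian $\rho$-invariants of \cite{COT03,KK,Dav}, and it borrows homoclinic points from algebraic dynamics \cite{LS} and a digit-counting argument in the spirit of \cite{SS}. Section \ref{S6} proves Theorem \ref{D}.

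\section{Background}\label{S2}

In this section we state the results that we quote, and prove two lemmas on linking forms.

Put $\Lambda=\Z[t^{\pm1}]$ and $\Lambda_\Q=\Q[t^{\pm1}]$. The letter $k$ always denotes a prime power. For a knot $K$, let $M$ be the zero surgery and $M_k$ its $k$-fold cyclic cover. Let $A$ be the Alexander module, which is $\Z$-torsion-free, and $\Bl$ the Blanchfield form. The finite module $H_1(\Sigma_k)=A/(t^k-1)A$ carries the linking form $\lk$. For $x\in A$ we write $x_{k,p}$ for the $p$-primary component of its image in $H_1(\Sigma_k)$.

An element $x\in H_1(\Sigma_k)$ gives a character $\chi_x=\exp(2\pi i\lk(x,-))$. Since $H_1(M_k)=H_1(\Sigma_k)\oplus\Z$, each $z\in\CC^*$ then gives a character $\chi_x\otimes z$ of $\pi_1(M_k)$.

\subsection{Algebraic concordance}\label{alg}

Let $V_K$ be the $\delta$-primary summand of $A\otimes\Q$. Its length is the exponent of $\delta$ in $\Delta_K$. The form $(V_K,\Bl)$ defines a class in the Witt group $W_\delta$ of $\delta$-primary linking forms, and $\G\to\bigoplus_\delta W_\delta$ is injective \cite{Lev,Kea}. If $Z$ is the exterior of a slice disc, the kernel of the map from $V_K$ to the rational Alexander module of $Z$ is a metaboliser.

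Call $\delta$ \emph{hyperbolic} if it has no root on the unit circle. In that case it has a root outside the unit circle, by symmetry.

The group $W_\delta$ is the Witt group of hermitian forms over $E$. It has a signature for each root of $\delta$ on the unit circle, and each signature is congruent to the length modulo $2$. A class with even length and zero signatures has order at most $2$ (\cite{Lev}, \cite[Chapter 10]{Sch}). So \emph{if $\delta$ is not hyperbolic, then $W_\delta$ is a sum of copies of $\Z$ and $\Z_2$}.

\subsection{Casson--Gordon invariants}

Let $x\in H_1(\Sigma_k)$ have order a power of $p$, allowing $x=0$. There is a Casson--Gordon invariant $\tau(x)\in W(\CC(s))\otimes\Q$, with averaged signatures $\sigma_z\tau(x)\in\Q$ for $|z|=1$. For odd $p$ there is also a twisted Alexander polynomial $\Delta_x(s)$. We regard it as an element of the group of symmetric rational functions over $\Q(\zeta_{p^\infty})$ modulo monomials, $s-1$ and norms. This group has exponent $2$. Enlarging the field from $\Q(\zeta_{p^r})$, $r\ge1$, loses nothing, since the finite extensions involved have odd degree.

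We use the following facts \cite{CG,Gil83,Lit,KL99a,KL99b,HKL}.
\begin{enumerate}
\item[(CG1)] For all but finitely many $z$ on the unit circle, $H_*(M_k;\chi_x\otimes z)=0$, and $\sigma_z\tau(x)$ is, up to a universal sign, the $\rho$-invariant \cite{APS} of $(M_k,\chi_x\otimes z)$.
\item[(CG2)] Under connected sum, $\tau$ adds and $\Delta$ multiplies. Their values at $x=0$ depend only on the algebraic concordance class.
\item[(CG3)] If $K$ is slice, the kernel of the map from $H_1(\Sigma_k)$ to the first homology of the branched cover of the slice disc is an invariant metaboliser. Both $\tau(x)$ and $\Delta_x$ are trivial for every $x$ of prime power order in this kernel.
\end{enumerate}

The first lemma is essentially due to Livingston and Naik \cite{LN01}.

\begin{lemma}\label{cong}
We have $\sigma_z\tau(x)\equiv\pm2\lk(x,x)$ mod $\Z$, where the sign depends only on conventions.
\end{lemma}
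\begin{proof}
Let $m$ be the order of $x$. Both sides make sense for any closed oriented $3$-manifold over $B(\Z_m\times\Z)$. Indeed, the self-linking of a class $\chi\in H^1(-;\Z_m)$ is obtained by evaluating $\pm\frac1m\chi\cup\beta\chi$, where $\beta$ is the Bockstein, and $M_k$ is bordant to $\Sigma_k$ over $B\Z_m$. The signatures of a bordism are integers, so both sides are homomorphisms $\Omega_3(\Z_m\times\Z)\to\Q/\Z$. This bordism group is $\Z_m$, generated by $L(m,1)$ with its standard character. There the signature invariant is $\pm(1-2/m)$ and the self-linking is $\pm1/m$.
\end{proof}

A \emph{lattice} in a finitely generated $\Lambda_\Q$-module is a finitely generated $\Lambda$-submodule which spans it over $\Q$. Any lattice contains a non-zero integer multiple of any other. A lattice meets each submodule in a lattice and maps onto a lattice in each quotient.

\begin{lemma}\label{growth}
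Let $\delta$ be hyperbolic, let $S\subset V_K$ be a submodule on which $\Bl$ is not identically zero, and let $L\subset A$ be a lattice in $S$. Then the orders of the elements $\lk(x_{k,p},x_{k,p})\in\Q/\Z$ are unbounded as $x\in L$, $k$ and $p$ vary.
\end{lemma}
\begin{proof}
Suppose they are bounded. Summing over $p$ and polarising gives an integer $c>0$ such that $c\lk(x,y)=0$ in $\Sigma_k$ for all $x,y\in L$ and all $k$. Choose $x,y\in L$ with $\Bl(x,y)\ne0$. After multiplying $x$ by a power of $\delta$, we have $\Bl(x,y)=h/\delta$ with $h\in\Lambda\setminus\delta\Lambda$.

Up to sign and order, the numbers $\lk(x,t^jy)$ are the coefficients modulo $\Z$ of $h/\delta\in\Q[t]/(t^k-1)$. This is because both forms are computed by inverting the equivariant linking matrix of a surgery description of $K$. Hence $ch\in(\delta,t^k-1)$, and so
\[ \prod_{\zeta^k=1}|\delta(\zeta)|=|\Lambda/(\delta,t^k-1)|\leq|\Lambda/(\delta,ch)|<\infty. \]
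The last ring is finite because $\delta$ is primitive and coprime to $h$. But the left side equals $|a|^k\prod_\omega|\omega^k-1|$, where $a$ is the leading coefficient and $\omega$ runs over the roots of $\delta$. This tends to infinity with $k$, since $\delta$ is hyperbolic.
\end{proof}

\section{Decorated linking forms}\label{S3}

This section is purely algebraic. We work in one of two categories:
\begin{itemize}
\item finite $\Lambda$-modules of $p$-power order, with $t$-invariant symmetric forms to $\Q/\Z$;
\item finitely generated $\delta$-primary $\Lambda_\Q$-modules, with hermitian forms to $\Q(t)/\Lambda_\Q$.
\end{itemize}
All forms are non-singular. Thus submodules satisfy $X^{\perp\perp}=X$ and $(X\cap Y)^\perp=X^\perp+Y^\perp$.

\subsection{The Witt group}

\begin{definition}
Let $\D$ be a contravariant functor from modules to abelian groups, with $\D(0)=0$. It need not be additive. Call $f\in\D(V)$ \emph{$N$-periodic} if it is pulled back from $V/N$. We call $\D$ a \emph{system of decorations} if every surjection $q\colon P\to V$ satisfies:
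\begin{enumerate}
\item[(D1)] $q^*$ is injective;
\item[(D2)] if $q^*f=g_1+\dots+g_n$ with $n\geq1$, and each $g_i$ is $Y_i$-periodic, then $f$ is $\bigcap_i q(Y_i)$-periodic.
\end{enumerate}
\end{definition}

The reader should think of $\D(V)$ as the functions on $V$ which vanish at $0$. A \emph{decorated form} is a form on a module $V$ together with some $f\in\D(V)$. An orthogonal sum is decorated by $\pi_1^*f_1+\pi_2^*f_2$, where the $\pi_i$ are the projections. The negative $-V$ is obtained by negating both the form and $f$. A \emph{metaboliser} of a decorated form is a submodule $P=P^\perp$ with $f|_P=0$.

A submodule $B\subset B^\perp$ is \emph{removable} if $f|_{B^\perp}$ is $B$-periodic. In that case $B^\perp/B$ is again a decorated form.

\begin{lemma}\label{reduce}
If $B$ is removable, then $V$ has a metaboliser if and only if $B^\perp/B$ has one.
\end{lemma}
\begin{proof}
The preimage of a metaboliser of $B^\perp/B$ is a metaboliser of $V$. Conversely, let $P$ be a metaboliser of $V$. Then
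\[ ((P\cap B^\perp)+B)^\perp=(P+B)\cap B^\perp=(P\cap B^\perp)+B. \]
So the image of $P\cap B^\perp$ in $B^\perp/B$ is its own orthogonal complement. The decoration vanishes on it by (D1).
\end{proof}

A metaboliser of $V'$ is removable in $V\oplus V'$, so metabolic summands can be cancelled. Also, the diagonal is a metaboliser of $V\oplus-V$. Decorated forms therefore make up a Witt group $\W(\D)$, in which \emph{a form is zero exactly when it has a metaboliser}. Applying Lemma \ref{reduce} to $V\oplus-(B^\perp/B)$ shows that $[V]=[B^\perp/B]$.

\subsection{Atoms and the structure theorem}

An \emph{atom} is a non-zero decorated form which has no non-zero removable submodule, whose decoration is not $N$-periodic for any $N\neq0$, and which is not an orthogonal sum of two non-zero decorated forms.

A \emph{subquotient} of $(V,f)$ is a decorated form $(S/(S\cap S^\perp),\bar f)$, where $S$ is a submodule and $\bar f$ pulls back to $f|_S$. A subquotient of a subquotient is a subquotient.

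\begin{theorem}\label{structure}
\begin{enumerate}
\item[(a)] Every decorated form is Witt equivalent to a sum of its subquotients, each of which is an atom or has zero decoration.
\item[(b)] Let $V_0$ have zero decoration and let $V_1,\dots,V_n$ be atoms. Then $V_0\oplus\dots\oplus V_n$ has a metaboliser if and only if $V_0$ has one and the atoms can be matched in pairs with $V_i\cong-V_j$.
\end{enumerate}
Hence $\W(\D)$ is the direct sum of the Witt group of undecorated forms, a copy of $\Z_2$ for each atom $X\cong-X$, and a copy of $\Z$ for each remaining pair $\{X,-X\}$, with atoms taken up to isomorphism.
\end{theorem}
\begin{proof}
(a) Use induction on the length. We may assume that $V$ is indecomposable and has no non-zero removable submodule. If $V\neq0$ is not an atom, then $f$ is $N$-periodic for some $N\ne0$. The submodule $N\cap N^\perp$ is removable, hence zero. So $V=(N,0)\oplus(N^\perp,f|_{N^\perp})$, which forces $V=(N,0)$.

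(b) The condition is clearly sufficient. Conversely, let $P$ be a metaboliser, with projections $\pi_j\colon P\to V_j$. Fix $i\geq1$, and let $j$ and $l$ run over $\{1,\dots,n\}\setminus\{i\}$. We have
\begin{equation}\label{vanish}
\pi_i^*f_i=-\sum_j\pi_j^*f_j,
\end{equation}
and the $j$th term is $\ker\pi_j$-periodic. (If the sum is empty, regard it as a single $P$-periodic term.)

Let $B=P\cap V_i$. Then $\pi_i(P)$ is the orthogonal complement of $B$ in $V_i$, and $B$ lies in every $\ker\pi_j$. By (D2), $B$ is removable in $V_i$. So $B=0$ and $\pi_i$ is onto.

Now put $B_{ij}=\pi_i(P\cap(V_i\oplus V_j))=(P+V_j)\cap V_i$. Since $(\ker\pi_j)^\perp=P+V_j$, the orthogonal complement of $B_{ij}$ in $V_i$ is $\pi_i(\ker\pi_j)$. By (D2), $f_i$ is $(\sum_jB_{ij})^\perp$-periodic. As $V_i$ is an atom, it follows that $V_i=\sum_jB_{ij}$.

For $j\neq l$, the submodules $P\cap(V_i\oplus V_j)$ and $P\cap(V_i\oplus V_l)$ are orthogonal and share only the $i$th coordinate. Hence $B_{ij}\perp B_{il}$, and $V_i$ is the orthogonal direct sum of the $B_{ij}$. Let $e_j\colon V_i\to B_{ij}$ be the projections.

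Since $P$ meets neither $V_i$ nor $V_j$, the submodule $P\cap(V_i\oplus V_j)$ is the graph of an isomorphism $a_{ij}\colon B_{ij}\to B_{ji}$, which negates the form. Pull \eqref{vanish} back along the map $V_i\to P$ given by $y\mapsto y+\sum_ja_{ij}e_jy$. We get
\[ f_i=-\sum_je_j^*a_{ij}^*f_j. \]
So $V_i=\bigoplus_jB_{ij}$ as a decorated form. Therefore $V_i=B_{ij}$ for a single $j$, and by symmetry $V_j=B_{ji}$. The map $a_{ij}$ is an isomorphism $V_i\cong-V_j$, and this gives the matching. Cancelling the matched pairs shows that $V_0$ has a metaboliser.
\end{proof}

\section{Detecting infinite order}\label{S4}

We now apply Theorem \ref{structure} twice: first to one branched cover, and then to all of them together. Axiom (D2) will come from the following observation.

\begin{lemma}\label{diff}
Let $q\colon P\to V$ be a surjection of abelian groups, and $f$ a function from $V$ to an abelian group $D$. Suppose that $f\circ q=g_1+\dots+g_n$, where $g_i$ is invariant under translation by a subgroup $Y_i$. Let $w\in\bigcap_i q(Y_i)$. If $f$ is invariant under translation by $cw$, where $c>0$ and $D$ has no $c$-torsion, then $f$ is invariant under translation by $w$.
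\end{lemma}
\begin{proof}
Write $T_y$ for translation by $y$, and choose $y_i\in Y_i$ over $w$. The operator $\prod_i(T_{y_i}-1)$ kills every $g_i$, so $(T_w-1)^nf=0$. We also have $(T_w^c-1)f=0$, and $T_w^c-1\equiv c(T_w-1)$ modulo $(T_w-1)^2$. If $n\geq2$, it follows that $c(T_w-1)^{n-1}f=0$. We can thus lower the exponent until it is $1$.
\end{proof}

\subsection{A single branched cover}

Let $D$ be the group in which the pair $(\tau(x),\Delta_x)$ lies, omitting $\Delta_x$ if $p=2$. It has no $p$-torsion. By Lemma \ref{diff}, the functions $V\to D$ which vanish at $0$ form a system of decorations on finite modules of $p$-power order. Decorate the $p$-primary part of $(H_1(\Sigma_k),\lk)$ by
\[ f(x)=\big(\tau(x)-\tau(0),\ \Delta_x/\Delta_0\big), \]
and let $\Phi_{k,p}(K)$ be its Witt class. By (CG2) and (CG3), $\Phi_{k,p}$ is a homomorphism on $\C$. Its kernel consists exactly of the knots which pass the $(k,p)$-test.

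\begin{proposition}\label{finite}
The image of $\Phi_{k,p}$ lies in a direct sum of copies of $\Z$ and $\Z_2$.
\end{proposition}
\begin{proof}
Let $p$ be odd. If $f|_S=0$, then $S\subset S^\perp$ by Lemma \ref{cong}. So every subquotient with zero decoration is zero, and $\Phi_{k,p}(K)$ is a sum of atoms.

For $p=2$ it suffices to see that the undecorated Witt group has exponent $2$. Each class is represented by a form with no non-zero isotropic submodule. Every submodule of such a form is a summand. The module is therefore semisimple and killed by $2$, so the form equals its negative.
\end{proof}

For comparison with \cite{Col}, we spell out the cyclic case.

\begin{corollary}\label{cyclic}
Suppose that the $p$-primary part of $H_1(\Sigma_2)$ is cyclic, and that $f$ is not identically zero on its subgroup $H$ of order $p$. Then this decorated form is an atom. If $K$ has finite order, there is an $a$ with $a^2\equiv-1$ mod $p$ such that $f(ax)=-f(x)$ for all $x\in H$.
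\end{corollary}
\begin{proof}
Every non-zero submodule contains $H$. The function $f$ vanishes on removable submodules, and on any $N$ for which it is $N$-periodic. So the form is an atom. If $K$ has finite order, the atom is isomorphic to its negative, and the isomorphism is multiplication by some $a$.
\end{proof}

For $p\equiv1$ mod $4$, this shows that the last condition in each of \cite[Theorems 5.3.6 and 5.4.2]{Col} is sufficient on its own.

\subsection{All covers at once}

For a $\delta$-primary module $V$, consider families $f=(f_{k,p})$ of functions $L\to\Q$ defined on a common lattice $L\subset V$. We require that $f_{k,p}(0)=0$, and that $f_{k,p}$ be invariant under translation by $c_{k,p}L$ for some integer $c_{k,p}>0$. Identify two families if they agree on some smaller lattice, and call the resulting group $\D_\delta(V)$.

\begin{lemma}
$\D_\delta$ is a system of decorations.
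\end{lemma}
\begin{proof}
Axiom (D1) holds because surjections carry lattices to lattices. For (D2), put $N=\bigcap_iq(Y_i)$. Choose a lattice $L_P\subset P$ on which the given identity holds, and on which each $g_i$ is invariant under $Y_i\cap L_P$. Let $L=q(L_P)$. By Lemma \ref{diff}, every $f_{k,p}\colon L\to\Q$ is invariant under $L'=\bigcap_iq(Y_i\cap L_P)$, which is a lattice in $N$. Choose $c>0$ with $c(L\cap N)\subset L'$. Then $f|_{cL}$ is invariant under $cL\cap N=c(L\cap N)$, so it descends to a lattice in $V/N$.
\end{proof}

Decorate $(V_K,\Bl)$ by
\[ f_{k,p}(x)=\sigma_1\tau(x_{k,p})-\sigma_1\tau(0_{k,p}),\qquad x\in A\cap V_K, \]
and let $\Psi_\delta(K)\in\W(\D_\delta)$ be its class.

\begin{proposition}\label{global}
$\Psi_\delta$ is a homomorphism on $\C$. If $\delta$ is hyperbolic, its image lies in a direct sum of copies of $\Z$ and $\Z_2$.
\end{proposition}
\begin{proof}
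Additivity follows from (CG2). Let $Z$ be a slice disc exterior for $K$, with Alexander module $A(Z)$, and let $P$ be the kernel of $V_K\to A(Z)\otimes\Q$. The image of $A\cap P$ in $A(Z)$ is finitely generated over $\Lambda$ and is $\Z$-torsion. So some lattice $c(A\cap P)$ maps to zero in $A(Z)$. It then maps to zero in $A(Z)/(t^k-1)A(Z)$, the first homology of the branched cover of the disc, for every $k$. By (CG3), all the $f_{k,p}$ vanish on this lattice. Thus $P$ is a metaboliser of the decorated form.

If $\delta$ is hyperbolic and $f|_S=0$, then Lemmas \ref{cong} and \ref{growth} show that $S\subset S^\perp$. So $\Psi_\delta(K)$ is a sum of atoms, and Theorem \ref{structure} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $K$ have finite order in $\C$. If $\delta$ is hyperbolic, then $2\Psi_\delta(K)=0$ by Proposition \ref{global}. Forgetting the decoration gives $2[V_K]=0$ in $W_\delta$. For all other $\delta$, the same equation holds by Section \ref{alg}. So $2K$ is algebraically slice, and $K$ does not have algebraic order $4$. Since $\G$ has elements of order $4$, the map $\C\to\G$ has no section.
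\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The first statement is Proposition \ref{finite} and the discussion before it. For the second, take the product of all the $\Phi_{k,p}$, the $\Psi_\delta$ for hyperbolic $\delta$, and the maps $\C\to W_\delta$ for the remaining $\delta$. Levine's homomorphism factors through the image $I$, which is a countable subgroup of $\prod\Z\times\prod\Z_2$.

Countable subgroups of $\prod\Z$ are free by Specker's theorem, so $I$ is the sum of a free abelian group and a $\Z_2$-vector space. The first has infinite rank because $I$ maps onto $\G$. The second is infinite because of the amphicheiral two-bridge knots with the distinct irreducible Alexander polynomials $m^2t^2-(2m^2+1)t+m^2$.
\end{proof}

\section{The Alexander polynomial of a finite order knot}\label{S5}

An atom of order $2$ has an isomorphism to its negative, whose square is an automorphism. In this section we build a decoration on $V_K$ for which such automorphisms are severely restricted. Until Section \ref{proofC}, $\delta$ is hyperbolic.

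\subsection{The $\rho$-invariant of a trace}

A \emph{mixed representation} of a group is a probability measure on its unitary representations $\alpha$ of some bounded dimension. Its character, twisted Betti numbers and $\rho$-invariant are defined by dividing the usual quantities by $\dim\alpha$ and averaging.

A pointwise limit $\theta$ of such characters is a trace, and defines a finite von Neumann algebra. The $L^2$-Betti numbers of a finite complex with these coefficients are the masses at $0$ of the spectral measures of the cellular Laplacians. If $\theta_n\to\theta$, these measures converge weakly. So the Betti numbers are upper semicontinuous in $\theta$. Call $\theta$ \emph{acyclic} if they all vanish.

The next lemma uses the standard heat kernel method; compare \cite{ChG}.

\begin{lemma}\label{cont}
Let $M$ be a closed oriented $3$-manifold. There is a function $\rho(M,\theta)$ on the acyclic limit traces of $\pi_1(M)$ which is continuous for pointwise convergence and has the following property. If the characters of a sequence of mixed representations converge to $\theta$, then their $\rho$-invariants converge to $\rho(M,\theta)$.
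\end{lemma}
\begin{proof}
Fix a metric, and let $D$ be the odd signature operator on the universal cover. For $g\in\pi_1(M)$, let $K_s(g)$ and $H_s(g)$ be the integrals over a fundamental domain of the pointwise traces of $gDe^{-sD^2}$ and $ge^{-sD^2}$. Put
\[ \rho_T(\theta)=\frac1{\sqrt\pi}\sum_{g\ne1}(\theta(g)-1)\int_0^Ts^{-1/2}K_s(g)\,ds,\qquad h_T(\theta)=\sum_g\theta(g)H_T(g). \]
The kernels satisfy Gaussian off-diagonal bounds for $s\leq T$ \cite{CGT}. The group grows at most exponentially, and its non-trivial elements have displacement bounded away from zero. So both sums converge absolutely, uniformly in $\theta$, and are continuous in $\theta$.

An eigenvalue $\lambda$ contributes at most $e^{-T\lambda^2}$ in absolute value to the part $s\geq T$ of the integral defining $\eta$. Hence a mixed representation with character $\theta'$ and $\rho$-invariant $\rho'$ satisfies
\[ |\rho'-\rho_T(\theta')|\leq h_T(\theta')+\eps_T, \]
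where $\eps_T\to0$ bounds the tail of the untwisted $\eta$-invariant.

As $T\to\infty$, $h_T(\theta)$ decreases to the von Neumann dimension of the kernel of the twisted operator. For acyclic $\theta$ this is zero, by the $L^2$ de Rham theorem for flat Hilbert bundles over a finite von Neumann algebra \cite{Shu}. The displayed inequality now shows that the $\rho$-invariants of all approximating sequences have a common limit $\rho(M,\theta)$, and that $|\rho(M,\theta)-\rho_T(\theta)|\leq h_T(\theta)+\eps_T$. Continuity follows from this bound and the continuity of $\rho_T$ and $h_T$.
\end{proof}

\subsection{Generic states}

Let $Y$ be a $\delta$-primary module, or a $\Lambda$-submodule of one. A \emph{state} on $Y$ is a $t$-invariant positive definite function $\phi$ with $\phi(0)=1$. Equivalently, $\phi(y)$ is the expectation of $\chi(y)$, where $\chi$ is a random character of $Y$ with $t$-invariant law. Products, pull-backs and extensions by zero of states are states. Extending $\phi$ by zero to $\Gamma=Y\rtimes\Z$ gives a trace $\theta_\phi$.

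Call $\phi$ \emph{generic} if, for each non-zero $F\in\CC[Y]$, we have $\chi(F)\neq0$ almost surely.

We will twice use the following embedding. Choose $e$ with $\delta^eY=0$, and put $R=\Lambda/(\delta^e)$. Then $Y$ embeds in $(R\otimes\Q)^r$ for some $r$, and after scaling we may assume that any given lattice lands in $R^r$. Since $\delta$ is hyperbolic, the Fourier coefficients of $\delta^{-e}$ on the unit circle decay exponentially.

\begin{lemma}\label{states}
\begin{enumerate}
\item[(a)] Genericity is preserved by restriction, by multiplication by any state, and by extension by zero.
\item[(b)] On any finitely generated subgroup of $\Gamma$, the trace $\theta_\phi$ is a limit of characters of mixed representations.
\item[(c)] If $\phi$ is generic, then a finite free $\Q\Gamma$-complex which is acyclic over the Ore field of $\Q\Gamma$ is $\theta_\phi$-acyclic.
\end{enumerate}
\end{lemma}
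\begin{proof}
(a) Restriction is clear. A product of states corresponds to a product of independent random characters, and we condition on the other factor.

For extension by zero from $Y'$, let $F\ne0$ be supported in a finitely generated subgroup $Y_0$. Choose a basis $y_1,\dots,y_n$ of $Y_0$ such that $Y_0\cap Y'$ is spanned by non-zero multiples of $y_1,\dots,y_l$. The values $\chi(y_i)$ with $i>l$ are uniformly distributed, and independent of each other and of the first $l$. By Fubini's theorem we may therefore assume $l=n$. The product of the twists of $F$ by all characters of the finite group $Y_0/(Y_0\cap Y')$ is then a non-zero element of $\CC[Y']$ divisible by $F$. So $\chi(F)\ne0$ almost surely.

(b) It suffices to treat a lattice, and hence, extending by zero, the case $Y=R^r$. A character $\chi$ is then a two-sided sequence in $(\R/\Z)^r$ killed by $\delta^e$, where $t$ acts as the shift. Lift it to a sequence $v$ in $[0,1)^r$. Then $w=\delta^ev$ is integral, and bounded independently of $\chi$.

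Let $w'$ be the $n$-periodic sequence which agrees with $w$ on $[0,n)$. The sequence $\delta^{-e}w'$ defines a $t^n$-invariant character $\chi'$. On $[0,n)$ it differs from $v$ by an amount exponentially small in the distance to the endpoints. So the expectation of $\frac1n\sum_{j=0}^{n-1}\chi'(t^jy)$ tends to $\phi(y)$ as $n\to\infty$. Now induce $\chi'\otimes z$ from $Y\rtimes n\Z$ to $\Gamma$, and average over $\chi'$ and $|z|=1$. The resulting characters converge to $\theta_\phi$.

(c) Let $\mu$ be the law of $\chi$, and use the algebra $L^\infty(\mu)\rtimes\Z$. A non-zero element $\sum F_jt^j\in\Q\Gamma$ acts on $L^2(\mu;\ell^2\Z)$ as a family of difference operators whose extreme coefficients almost surely never vanish. The kernels of these operators have bounded dimension. The diagonal entries of the projections onto the kernels therefore have bounded sum. By $t$-invariance they all have the same expectation, which must be zero. So the element is injective, and is invertible in the algebra of affiliated operators. The Ore field thus maps into that algebra, and (c) follows.
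\end{proof}

\subsection{A decoration by $\rho$-invariants}

Call a state on a $\delta$-primary module \emph{regular} if it is pulled back from a generic state on a quotient $\Lambda_\Q$-module. The constant state $1$ is regular. By Lemma \ref{states}(a), regular states are closed under pull-back and under extension by zero.

Let $V^\vee$ be the module of conjugate-linear maps $V\to\Q(t)/\Lambda_\Q$. Define $\D'_\delta(V)$ to be the group of real functions on the regular states of $V^\vee$ which vanish at $1$.

\begin{lemma}
$\D'_\delta$ is a system of decorations.
\end{lemma}
\begin{proof}
Extension by zero gives (D1). For $N\subset V$, define $(e_Nf)(\phi)=f(\phi\cdot\mathbf 1_{(V/N)^\vee})$. The operators $e_N$ are commuting idempotents on the space of all real functions of regular states. A decoration $f$ is $N$-periodic exactly when $e_Nf=f$. Moreover $e_Yq^*=q^*e_{q(Y)}$.

In the situation of (D2), put $N=\bigcap_iq(Y_i)$ and replace $Y_i$ by $Y_i\cap q^{-1}(N)$, so that $q(Y_i)=N$. Applying $\prod_i(1-e_{Y_i})$ gives $q^*(1-e_N)f=0$. Hence $e_Nf=f$.
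\end{proof}

The Blanchfield form identifies $V_K^\vee$ with $V_K$, and $S^\vee$ with $V_K/S^\perp$ for a submodule $S$. Given a state $\phi$ on $V_K$ or on one of its quotients, pull $\theta_\phi$ back along $\pi_1(M)\to V_K\rtimes\Z$. If the result is acyclic on $M$, call $\phi$ acyclic and put $\rho_K(\phi)=\rho(M,\theta_\phi)$. This depends only on the values of $\phi$ on the image of $A$.

Zero surgeries and slice disc exteriors are acyclic over the Ore field of $\Q[Y\rtimes\Z]$, for any coefficient system lifting the abelianisation \cite[Section 2]{COT03}. So regular states are acyclic, and we obtain a decoration
\[ f_K=\rho_K-\rho_K(1)\in\D'_\delta(V_K). \]

\begin{proposition}\label{hom}
The assignment $K\mapsto[V_K,\Bl,f_K]$ is a homomorphism $\C\to\W(\D'_\delta)$.
\end{proposition}
\begin{proof}
Let $Z$ be a compact oriented $4$-manifold of signature zero over $Y\rtimes\Z$. Suppose that $Z$ and $\partial Z$ are acyclic over the Ore field, and let $\phi$ be generic on $Y$. The signature theorem \cite{APS}, which remains valid for topological $Z$, bounds the total $\rho$-invariant of $\partial Z$ in any mixed representation by the second twisted Betti number of $Z$. Approximate $\theta_\phi$ using Lemma \ref{states}(b). These Betti numbers tend to zero, by Lemma \ref{states}(c) and semicontinuity. By Lemma \ref{cont}, the invariants $\rho(-,\theta_\phi)$ of the boundary components sum to zero.

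For additivity, apply this to the standard cobordism from the zero surgeries of $K$ and $K'$ to that of $K\#K'$ (see \cite{COT04,Dav}). It has signature zero, and is homotopy equivalent to the union of the first two along a meridian. By Mayer--Vietoris it is acyclic over the Ore field, and its Alexander module is the direct sum of those of $K$ and $K'$.

If $K$ is slice, apply it to the disc exterior $Z$. Let $P$ be the associated metaboliser of $\Bl$. Then $P^\vee=V_K/P$ embeds in the $\delta$-primary part of $A(Z)\otimes\Q$. Every regular state on $P^\vee$ extends by zero to a regular state there, so $\rho_K$ vanishes on it. Thus $f_K|_P=0$.
\end{proof}

The invariant $\rho_K$ involves an integral over the circle, so Lemma \ref{cong} does not apply to it directly. We get around this with Galois conjugation.

\begin{lemma}\label{nonconst}
If $\Bl$ is not identically zero on the submodule $S\subset V_K$, then $\rho_K$ is not constant on the acyclic states of $S^\vee$.
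\end{lemma}
\begin{proof}
Suppose that it is constant. Let $x\in H_1(\Sigma_k)$ have $p$-power order and lie in the image of $A\cap S$. All the elements $y_{k,p}$ with $y\in A\cap S$ are of this kind.

By Gauss's lemma, elements of $A$ which are orthogonal for the rational Blanchfield form are orthogonal for the integral one. Hence $\chi_x$ factors through the image of $A$ in $S^\vee$. Average it over its $t$-orbit and extend by zero, to get a state $\phi_x$ on $S^\vee$. On $\pi_1(M)$, its trace is the character of the mixed representation obtained by inducing $\chi_x\otimes z$ from $\pi_1(M_k)$ and averaging over $|z|=1$. It is acyclic by (CG1). Write $r_x(z)$ for the $\rho$-invariant of $(M_k,\chi_x\otimes z)$. Since $\eta$-invariants are unchanged by induction,
\begin{equation}\label{int}
\int_0^1(r_x-r_0)(e^{2\pi iv})\,dv=k\big(\rho_K(\phi_x)-\rho_K(1)\big)=0.
\end{equation}

Let $g$ be the genus of $K$. The module $H_1(M_k;\CC[s^{\pm1}])$, twisted by $\chi_x$, is torsion. Cutting along a capped Seifert surface presents it by at most $2g$ relations which are linear in $s$. So it has dimension at most $2g$ over $\CC$, while $H_0$ has dimension at most $1$.

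Let $J_x$ be the set of $z\in\CC^*$ for which $H_0$ or $H_1$ of $(M_k;\chi_x\otimes z)$ is non-zero. It follows that $|J_x|\leq2g+1$, and that for $|z|=1$ the kernel of the odd signature operator has dimension at most $2g+2$. So $r_x$ is continuous away from $J_x$, and its jumps are at most $4g+4$. By (CG1) and Lemma \ref{cong}, $r_x-r_0$ is a step function with values in $c+\Z$ between its jumps, where $c=\pm2\lk(x,x)$.

If the jumps are $n_z$ at $z=e^{2\pi iv}$, then \eqref{int} gives $c\equiv\sum n_zv$ mod $\Z$. That is,
\[ e^{2\pi ic}=\prod_{z\in J_x\cup J_0}z^{n_z},\qquad n_z\in\Z,\quad|n_z|\leq8g+8. \]
Apply this formula to $bx$, with $b$ prime to $p$. Then $c$ becomes $b^2c$. Choose an automorphism $\gamma$ of $\CC$ which raises the $p$-power roots of unity to the power $b$. We have $J_{bx}=\gamma(J_x)$ and $J_0=\gamma(J_0)$. Applying $\gamma^{-1}$ shows that $e^{2\pi ibc}$ is also a product of powers of the elements of $J_x\cup J_0$, with exponents at most $8g+8$ in absolute value.

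There are at most $(16g+17)^{4g+2}$ such products. So the order of $c$ in $\Q/\Z$ is bounded in terms of $g$ alone. This contradicts Lemma \ref{growth}.
\end{proof}

\subsection{Symmetries of the decoration}

Let $u$ be an automorphism of a $\delta$-primary module $X$. An \emph{eigenvalue} of $u$ is its image $\lambda$ in a residue field of the finite-dimensional algebra $\Q[t,u]\subset\operatorname{End}(X)$. This field is a finite extension of $E$. Call $\lambda$ \emph{dependent} if $\lambda^m=t^j$ for some $m\geq1$ and $j$, and \emph{independent} otherwise.

We need the unit equation theorem \cite{Eve}: in a finitely generated multiplicative subgroup of a number field, the equation $x_1+\dots+x_n=1$ has only finitely many solutions with no vanishing subsum.

\begin{lemma}\label{noise}
Let $L$ be a lattice in a $\delta$-primary module $Y$. There are generic states $\psi_\eps$ on $Y$, for $\eps>0$, with the following properties.
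\begin{enumerate}
\item[(a)] $\psi_\eps\to1$ pointwise on $L$ as $\eps\to0$.
\item[(b)] If $u$ is an automorphism of a submodule $X\subset Y$ with only independent eigenvalues, and $0\ne y\in X$, then $\psi_\eps(u^my)\to0$ as $m\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Embed $Y$ in $(R\otimes\Q)^r$ with $L\subset R^r$. We define $\psi_\eps$ on $R^r$, extend it by zero, and restrict it to $Y$.

For $a\in\Lambda$, let $c_j(a)\in\R$ be the $j$th Fourier coefficient of $a/\delta^e$. Then $h_{ij}(a_1,\dots,a_r)=\exp(2\pi\sqrt{-1}\,c_j(a_i))$ is a well-defined character of $R^r$. Let $\xi_{ij}$ be independent Poisson variables with mean $\eps$. The product $\chi=\prod h_{ij}^{\xi_{ij}}$ converges almost surely and has $t$-invariant law. Its state is
\[ \psi_\eps(a)=\exp\Big(\eps\sum_{i,j}(h_{ij}(a)-1)\Big). \]
This satisfies (a).

\emph{Step 1: $\psi_\eps$ is generic.} Let $F\in\CC[R^r]$ have $n\geq1$ terms, and let $\Omega$ be the event $\chi(F)=0$. Put $d=\deg\delta^e$, and let $I_l$ be the set of pairs $(i,j)$ with $l<j\leq l+d$.

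Suppose that $a\in\Lambda$ is not divisible by $\delta^e$. For large $j$ the numbers $c_j(a)$ are small and satisfy a linear recurrence of order $d$. They are not eventually zero, because $a/\delta^e$ has a pole at every root of $\delta$, including one outside the unit circle. So no $d$ consecutive ones are all integers once $j$ is large. Hence, for large $l$, the characters $h_{ij}$ indexed by $I_l$ separate the points of the support of $F$.

Fix the variables outside $I_l$. As a function of those in $I_l$, $\chi(F)$ is a non-trivial combination of $n$ distinct exponentials. By polynomial interpolation, it cannot vanish on all of $\{0,\dots,n-1\}^{I_l}$. So the conditional probability of $\Omega$, given the variables outside $I_l$, is at most a constant $\kappa<1$ independent of $l$. As $l\to\infty$, these conditional probabilities converge in $L^2$ to the indicator function of $\Omega$. Therefore $\Omega$ has probability zero. By Lemma \ref{states}(a), the resulting state on $Y$ is generic too.

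\emph{Step 2: an upper bound.} For $a\in R^r$, let $\|a\|$ be the least $\ell^2$-norm of the coefficients of a representative in $\Lambda^r$. By subtracting multiples of $\delta^e$, we can choose a representative with all $|c_j(a_i)|\leq\frac12$. We have $1-\cos2\pi v\geq8v^2$ for $|v|\leq\frac12$. Parseval's identity then gives $|\psi_\eps(a)|\leq\exp(-C\eps\|a\|^2)$ for a constant $C>0$.

\emph{Step 3: proof of (b).} If (b) fails, then for infinitely many $m$ the element $u^my$ lies in $R^r$ and has bounded norm. Map $Y'=\Q[t,u]y$ onto a residue field $E'$ by sending $y$ to $1$. Then $u^my$ maps to $\lambda^m$, for an independent eigenvalue $\lambda$. Write this map as $\sum_i b_i\ell_i$, where the $b_i$ are a basis of $E'$ over $E$ and the $\ell_i\colon Y'\to E$ are $\Lambda_\Q$-linear.

The ring $R\otimes\Q$ is self-injective. So each $\delta^{e-1}\ell_i\colon Y'\to R\otimes\Q$ extends to $(R\otimes\Q)^r$, and is given by a row of elements of $\Lambda_\Q$. Let $c$ be a common denominator for these rows. For our values of $m$, the element $c\,\delta^{e-1}\ell_i(u^my)$ is represented by an integer Laurent polynomial of bounded $\ell^2$-norm. Dividing by $\delta^{e-1}$ keeps it integral, by Gauss's lemma. It also keeps it bounded, since $\delta$ has no zero on the unit circle.

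Thus $c\lambda^m$ is a sum of a bounded number of terms $\pm b_it^j$. Take a shortest such sum, which has no vanishing subsum, and divide by $c\lambda^m$. By the unit equation theorem, the terms $\pm b_it^j/(c\lambda^m)$ lie in a finite set. So $t^j/\lambda^m=t^{j'}/\lambda^{m'}$ for some $m\ne m'$, which contradicts independence.
\end{proof}

\begin{proposition}\label{rigid}
Let $(X,f)$ be a non-zero subquotient of $(V_K,f_K)$. Then $f\neq0$, and every eigenvalue of every automorphism of the decorated form $(X,f)$ is dependent.
\end{proposition}
\begin{proof}
Write $X=S/(S\cap S^\perp)$, so that $X^\vee\subset S^\vee$. Apply Lemma \ref{noise} to $Y=S^\vee$, taking $L$ to be the image of $A$. For every state $\phi$ on $Y$, the product $\phi\psi_\eps$ is generic. If $\phi$ is acyclic, then $\rho_K(\phi\psi_\eps)\to\rho_K(\phi)$ as $\eps\to0$, by Lemma \ref{cont}. Lemma \ref{nonconst} therefore shows that
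\begin{equation}\label{notconst}
\text{the numbers }f_K(\phi\psi_\eps)\text{ are not all equal.}
\end{equation}
In particular $f\ne0$.

Now let $u$ be an automorphism with an independent eigenvalue. Decompose $X$ into its primary components over $\Q[t,u]$, and let $N$ be the sum of those with independent eigenvalue. Taking adjoints inverts both $t$ and $u$, and this preserves independence. So $N$ is orthogonal to the other components, and the form on $N$ is non-singular. Replacing $X$ by the subquotient $(N,f|_N)$, and choosing $S$ and $\psi_\eps$ accordingly, we may assume that all the eigenvalues of $u$ are independent. The same is then true of $u^\vee$, which the form identifies with $u^{-1}$.

Fix $\phi$ and $\eps$. Let $\omega_m$ be the state $(\phi\psi_\eps)\circ(u^\vee)^m$ on $X^\vee$, extended by zero to $Y$. It is generic. The value of $f_K$ on a regular state of $Y$ is the value of $f$ on its restriction to $X^\vee$, and $f$ is $u$-invariant. Hence $f_K(\omega_m)=f_K(\phi\psi_\eps)$ for all $m$.

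By Lemma \ref{noise}(b), $\omega_m$ converges pointwise to the generic state $\mathbf 1_{\{0\}}$. Continuity gives $f_K(\phi\psi_\eps)=f_K(\mathbf 1_{\{0\}})$ for all $\phi$ and $\eps$. This contradicts \eqref{notconst}.
\end{proof}

\subsection{From symmetries to polynomials}\label{proofC}

\begin{proof}[Proof of Theorem \ref{C}]
If $\delta$ is not hyperbolic, let $\nu_\delta$ be one of the signatures of Section \ref{alg}. So assume that $\delta$ is hyperbolic.

Let $X$ be a subquotient of $(V_K,f_K)$ of odd length, and suppose that $a\colon X\to-X$ is an isomorphism of decorated forms. Choose an $a$-invariant filtration of $X$ whose quotients are $E$-vector spaces. Let $\alpha\in E$ be the product of the determinants of $a$ on these quotients. By the Jordan--H\"older theorem, $\alpha$ does not depend on the filtration.

Using the filtration by orthogonal complements, we see that the adjoint of $a$ has determinant $\bar\alpha$. This adjoint is $-a^{-1}$ and the length is odd, so $\alpha\bar\alpha=-1$. Moreover, $\alpha^2$ is a product of conjugates over $E$ of eigenvalues of the automorphism $a^2$. By Proposition \ref{rigid}, some positive power of $\alpha$ is a power of $t$. So $\delta$ is exceptional.

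Now let $\delta$ be non-exceptional. Define $\nu_\delta$ by composing the homomorphism of Proposition \ref{hom} with the sum of those $\Z$-coordinates in Theorem \ref{structure} which belong to atoms of odd length. By Theorem \ref{structure}(a) and Proposition \ref{rigid}, $(V_K,f_K)$ is Witt equivalent to a sum of subquotients which are atoms. None of those of odd length is isomorphic to its negative, so each contributes $\pm1$ to $\nu_\delta(K)$. The parity of the length is a Witt invariant. Hence $\nu_\delta(K)$ has the parity of the exponent of $\delta$ in $\Delta_K$.

Finally, suppose that $\delta$ is exceptional and that $-1$ is not a square in $E$. Every root of unity in $E$ then has an odd power equal to $\pm1$. Dividing $m$ and $j$ by their greatest common divisor, and raising to an odd power, we obtain $\alpha^{m'}=\pm t^{j'}$ with $m'$ and $j'$ not both even. Multiplying by the conjugate equation gives $(-1)^{m'}=1$. So $m'$ is even and $j'$ is odd, and one of $\pm t$ is a square.
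\end{proof}

\section{Unknown concordance orders}\label{S6}

In this section we prove Theorem \ref{D}. Neither part needs a computer calculation.

\subsection{The knot $12n_{846}$}

\begin{proof}[Proof of Theorem \ref{D}(a)]
The Alexander polynomial of $12n_{846}$ is \cite{KI}
\[ \delta=5t^4-20t^3+31t^2-20t+5=t^2\big(5(t-2+t^{-1})^2+1\big). \]
Let $t$ be a root, and put $w=(t-2+t^{-1})^{-1}$. Then $w^2=-5$ and
\[ (t-t^{-1})^2=\frac{1+4w}{w^2}=-\Big(\frac{2-w}{w}\Big)^2. \]
So $\delta$ is irreducible and $E=\Q(\sqrt{-5},i)$. The involution fixes $w$ and sends $i$ to $-i$. The roots of unity in $E$ are $\pm1$ and $\pm i$.

The Newton polygon of $\delta$ at $5$ has slopes $\pm\frac12$, and $5$ has ramification index $2$ in $E$. So there is a valuation $v\colon E^*\to\Z$ with $v(t)=\pm1$. If $\alpha^m=t^j$, then $m$ divides $j$, and so $\alpha=i^lt^{j/m}$ for some $l$. But then $\alpha\bar\alpha=1$. Thus $\delta$ is not exceptional, and Theorem \ref{C} applies.
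\end{proof}

\subsection{Twist knots}

\begin{proof}[Proof of Theorem \ref{D}(b)]
Suppose that a linear combination of the $K_n$ with $n\ne0,1,2$ is slice. The Alexander polynomial of $K_n$ is $nt^2-(2n+1)t+n$. It has roots on the unit circle exactly when $n<0$. These roots are simple and differ for different $n$, so signature jumps show that no negative $n$ occurs.

Let $n\geq3$ and $N=4n+1\geq13$. Then $\Sigma_2(K_n)=\pm L(N,2)$. The lens space formula of \cite{APS} gives the $\rho$-invariants of its non-trivial characters, up to an overall sign, as
\[ \frac1N\sum_{l=1}^{N-1}\cot\frac{\pi l}N\cot\frac{2\pi l}N\Big(1-\cos\frac{2\pi lj}N\Big)=\frac{j(N-j)}N-1,\qquad0<j<N. \]
The sum is evaluated using $\cot v\cot2v=\frac12\csc^2v-1$ and $\sum_l\sin^2(\pi lj/N)\csc^2(\pi l/N)=j(N-j)$.

By \cite[Theorem 3]{CG}, the $\rho$-invariant of $(\Sigma_2,\chi_x)$ differs from $\sigma_1\tau(x)$ by at most $1$, with matching sign conventions, whenever the associated cover is a rational homology sphere. Here the cover is a lens space or $S^3$. Also $\tau(0)=0$ by (CG2), since $K_n$ has finite algebraic order.

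Let $p$ be a prime dividing $N$, and let $m_p(n)$ be the mean of $\sigma_1\tau(x)$ over the elements $x$ of order $p$. Averaging over $j=N/p,\dots,(p-1)N/p$ gives
\[ 0<\frac{N(p+1)}{6p}-2\ \leq\ |m_p(n)|\ \leq\ \frac{N(p+1)}{6p}. \]
By Corollary \ref{cyclic}, $\Phi_{2,p}(K_n)$ is the class of an atom. The number $m_p(n)$ is an invariant of this atom and changes sign with it, so the atom is not isomorphic to its negative.

Two different values of $N$ which are divisible by $p$ differ by at least $4p$. Their intervals are disjoint, because $4(p+1)/6>2$. So these atoms generate distinct $\Z$ summands in Theorem \ref{structure}, while $\Phi_{2,p}(K_n)=0$ if $p\nmid N$. Hence the coefficient of $K_n$ is zero whenever $p$ divides $4n+1$. Letting $p$ vary finishes the proof.
\end{proof}

\section{Further work}

We have not shown that $\C$ has no elements of order $4$, or none of odd order. What we have shown is that if $K$ has finite order, then $2K$ is algebraically slice and passes every $(k,p)$-test. Higher torsion would have to be detected by other invariants, and it is natural to ask for an analogue of Theorem \ref{structure} deeper in the filtration of \cite{COT03}.

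There is also a gap between Theorem \ref{C} and the Hartley--Kawauchi condition. We do not know whether $\alpha$ can always be chosen with $\alpha^2=t$ for a knot of finite order. A counterexample would be a torsion class containing no negative amphicheiral knot.

\end{document}
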